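\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,parskip}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Fermat curves in cyclotomic towers]{Galois cohomology and rational points of Fermat curves in cyclotomic towers}
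\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an abelian extension of $\Q$, possibly of infinite degree, in which finitely many primes ramify. We prove that the Fermat curve of degree $pq$ has finitely many $K$-points whenever $q$ is an odd prime and $p\geq 5$ is a prime unramified in $K$. It follows that Fermat's Last Theorem holds over $K$ for a set of exponents of density one. We also prove finiteness of the points of bounded degree over $K$ on some families of cyclic covers of the line. These results give new cases of a conjecture of Parshin and Zarhin. The proofs use the Galois action on mod $p$ homology and require no information about Mordell--Weil ranks.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the points of Fermat curves over infinite abelian extensions of $\Q$. For $N\geq 4$, let $X_N\subset\PP^2$ be the curve
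\[x^N+y^N=z^N.\]
For an integer $M$, let $\Q(\mu_{M^\infty})$ be the union of the fields $\Q(\mu_{M^n})$. This is the largest abelian extension of $\Q$ which is unramified at the primes not dividing $M$.

Anderson \cite{Anderson} described the Galois action on the homology of $X_N$. For a prime exponent satisfying Vandiver's conjecture, Davis, Pries, Stojanoska and Wickelgren \cite{DPSW} made this action explicit and studied its cohomology, with a view to restricting the rational points of the curve. Two features of the module are visible in their work: the Galois group of the cyclotomic field acts unipotently, and the space of invariants is large. Here we use these two features to restrict rational points in all layers of a cyclotomic tower at once.

The question comes from Iwasawa theory. Mazur \cite{Mazur} asked whether the Mordell--Weil theorem remains true over the cyclotomic $\Z_\ell$-extension of a number field. Parshin and Zarhin \cite{ZP} conjectured that Faltings's theorem does: a curve of genus at least $2$ should have finitely many points over such a field. The analogous statement for integral points on $\PP^1-\{0,1,\infty\}$ is false, as Siksek and Visser showed \cite{SV}.

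The known approach to the conjecture of Parshin and Zarhin is through Mazur's question. By theorems of Kato \cite[Theorem 14.4]{Kato} and Rohrlich \cite{Rohrlich}, a quotient of a modular Jacobian $J_1(n)$ has a finitely generated group of points over $\Q(\mu_{M^\infty})$. This settles the case of curves over $\Q$ which map nontrivially to such a quotient; see \cite[Section 1]{SV}. Among them are the $X_N$ with $N$ divisible by $3$, $4$ or $7$. For other exponents, the results that we know concern individual layers. Kolyvagin \cite{Kolyvagin} treats the exponent $\ell$ over a bounded number of layers of $\Q(\mu_{\ell^\infty})$. Freitas, Kraus and Siksek \cite{FKS} and Sahoo \cite{Sahoo} prove Fermat's Last Theorem over each layer of certain $\Z_\ell$-extensions, for prime exponents which are large in terms of the layer.

Our first main result is the following.

\begin{theorem}\label{Tintro1} (see Theorem \ref{Tfermat})
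Let $K$ be an abelian extension of $\Q$ in which finitely many primes ramify. Let $p\geq5$ be a prime which is unramified in $K$, and let $q$ be any odd prime, possibly equal to $p$. If $pq$ divides $N$, then $X_N(K)$ is finite.
\end{theorem}

For example, $X_{25}(\Q(\mu_{M^\infty}))$ is finite for every $M$ prime to $5$, and $X_{55}(\Q(\mu_{\ell^\infty}))$ is finite for every prime $\ell$.

Call a point of $X_N$ \emph{trivial} if $xyz=0$, or if $x/z$ and $y/z$ are roots of unity. The second alternative forces $(x/z)^N$ to be a primitive sixth root of unity.

\begin{corollary}\label{Cintro} (see Corollary \ref{Cdensity})
For every $M$, the set of $N$ such that all points of $X_N(\Q(\mu_{M^\infty}))$ are trivial has natural density one.
\end{corollary}

Here is an outline of the proof. We descend at a prime $p$ which does not ramify in the tower. Theorems of Washington \cite{Washington} and Friedman \cite{Friedman} say that the $p$-part of the class number is eventually constant in such a tower. We recall this in Section \ref{Sreview}. In Section \ref{Scohomology}, we deduce that the part of Galois cohomology which is new in a high layer behaves as it would for a regular prime. This is why no hypothesis of Vandiver type is needed.

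In Section \ref{Sdiscs}, we divide the difference of two $p$-adically close points by a power of $p$, using divisors supported in a disc. The cohomological results show that, for conjugate points, this division can also be done globally. Comparing the result with its complex conjugate gives a congruence, Theorem \ref{Tcongruence}. In Section \ref{Sfermat}, we show that conjugate points of $X_{pq}$ in a high layer are always $p$-adically close, and that the congruence forces them to be equal.

The argument does not use complex multiplication. Section \ref{Sdegree} applies it to families of cyclic covers. There it controls points of higher degree, so the base field need not be abelian. This is the second main result.

\begin{theorem}\label{Tintro2} (see Theorem \ref{Tdegree} and Example \ref{Egrid})
Let $d\geq1$ and let $p>2d+1$ be a prime with $p\equiv 3 \bmod 4$. Let $C/\Q$ be the smooth projective curve
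\[y^p=\prod_{b}\prod_{\zeta}\frac{x-b-(1-\zeta)}{x-b-(1-\zeta)^2},\]
where $\zeta$ runs over the primitive $p$th roots of unity, and $b$ runs over the Gaussian integers whose real and imaginary parts lie in $[-d,d]$. If $p\nmid M$, then $C$ has finitely many points of degree at most $d$ over $\Q(\mu_{M^\infty})$. In particular, the conjecture of Parshin and Zarhin holds for $C$ over every number field of degree at most $d$, for every $\ell\neq p$.
\end{theorem}

Several of the ideas have a history. Comparing a descent class with its complex conjugate goes back to Kummer. McCallum \cite{McCallum} combined $p$-descent with Chabauty's method for Fermat curves of regular prime exponent. Poonen and Stoll \cite{PS} and Stoll \cite{Stoll} divide a point of the Jacobian as far as possible and then test it against a Selmer group. We apply that strategy to the difference of two conjugate points.

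The results do not settle the conjecture for all Fermat curves. Theorem \ref{Tintro1} says nothing when $N$ is a prime or twice a prime, or when every prime factor of $N$ ramifies in $K$. Remark \ref{Rprime} explains the difficulty for prime $N$.

\section{Review of cyclic covers and class groups}\label{Sreview}

From now on, $p\geq5$ is a prime. Let $v$ be the valuation on $\Qpbar$ with $v(p)=1$, let $\OO$ be its valuation ring, and let $\m$ be the maximal ideal. We use the branch of the $p$-adic logarithm with $\log p=0$. For a number field $F$, write $F'=F(\mu_p)$. Complex conjugation on a CM field is denoted by $c$.

\subsection{The Galois action for a cyclic cover}

\begin{definition}
A \emph{split cover of degree $p^e$} over a number field $F$ is a smooth, projective, geometrically connected curve $C$ with an equation $y^{p^e}=g(t)$. Here $g\in F(t)$ is required to have all of its zeros and poles in $\PP^1(F(\mu_{p^e}))$, and to have a simple zero in $F'$.
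\end{definition}

Let $C$ be such a curve and let $J$ be its Jacobian. The last condition ensures that $C(F')\neq\emptyset$. Hence every point of $J$ over a field containing $F'$ is the class of a rational divisor.

\begin{lemma}\label{Lunipotent}
For each $n$, all composition factors of $J[p^n]$ as a $G_{F'}$-module are isomorphic to $\Z/p$ with the trivial action.
\end{lemma}

\begin{proof}
Let $F_1=F(\mu_{p^e})$. Since $F_1/F'$ is a $p$-extension, it is enough to show that $G_{F_1}$ acts unipotently on $J[p]=H^1(\overline C,\mu_p)$.

Let $\sigma$ generate the group of the cover. Then $\sigma-1$ is nilpotent on $J[p]$ and commutes with $G_{F_1}$. Each quotient $\ker(\sigma-1)^{i+1}/\ker(\sigma-1)^i$ embeds in $J[p]^\sigma$, so it suffices to treat $J[p]^\sigma$. Let $U\subset\PP^1$ be the complement of the zeros and poles of $g$, and let $V\subset C$ be its preimage. Then $J[p]^\sigma$ embeds in the middle term of the exact sequence
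\[H^1(\overline U,\mu_p)\to H^1(\overline V,\mu_p)^\sigma\to H^2(\langle\sigma\rangle,\mu_p).\]
The group $G_{F_1}$ acts trivially on both outer terms.
\end{proof}

Let $S$ be a finite set of rational primes which contains $p$ and outside which $J$ has good reduction. For a number field $E$, let $G_{E,S}$ be the Galois group of its maximal extension unramified outside $S$ and $\infty$.

Suppose that $f\in F'(C)^*$ has divisor $p^eA$. For any field $E\supset F'$, evaluating $f$ on divisors of degree zero gives a homomorphism
\begin{equation}\label{Edescent}
f:J(E)\to E^*/E^{*p^e}=H^1(E,\mu_{p^e}).
\end{equation}
Up to sign, this is the Kummer map followed by the Weil pairing with $[A]\in J[p^e]$; see \cite[Section 2]{Schaefer}. In particular, when $E$ is a number field, its image lies in $H^1(G_{E,S},\mu_{p^e})$.

\subsection{Regular extensions}

Let $L/F$ be a finite Galois extension of CM number fields with group $\Gamma$, and suppose that $p$ is unramified in $L$. Then $L'/L$ is totally ramified above $p$, and $\Gamma=\Gal(L'/F')$. Let $S$ be a finite set of rational primes containing $p$.

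\begin{definition}\label{Dregular}
An extension $L/F$ as above is \emph{$S$-regular} if:
\begin{enumerate}
\item it has degree prime to $p$ and is unramified outside $S$;
\item every prime of $F'$ above $S$ has a unique extension to $L'$;
\item the class numbers of $L'$ and $F'$ have the same $p$-part.
\end{enumerate}
\end{definition}

The following theorem is due to Washington \cite{Washington} for one prime and to Friedman \cite{Friedman} in general.

\begin{theorem}\label{TWF}
Let $E$ be an abelian number field, and let $\ell_1,\ldots,\ell_s$ be primes different from $p$. The $p$-part of the class number is bounded on the finite layers of the compositum of the cyclotomic $\Z_{\ell_i}$-extensions of $E$.
\end{theorem}

\begin{corollary}\label{Cregular}
Let $M\geq3$ be prime to $p$, and let $S$ contain the primes dividing $pM$. If $m$ is sufficiently large, then $\Q(\mu_{M^n})/\Q(\mu_{M^m})$ is $S$-regular for all $n\geq m$.
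\end{corollary}

\begin{proof}
Condition (1) holds for $m\geq1$. Every rational prime has an open decomposition group in $\Gal(\Q(\mu_p,\mu_{M^\infty})/\Q)$, which gives (2) for large $m$. For $n\geq1$, the $p$-part of the class number of $\Q(\mu_{pM^n})$ is nondecreasing in $n$, because the relative degrees are prime to $p$. It is bounded by Theorem \ref{TWF}, so (3) holds for large $m$.
\end{proof}

\section{Galois cohomology of regular extensions}\label{Scohomology}

In this section, $L/F$ is $S$-regular with group $\Gamma$, and $G=G_{L',S}$. Consider the idempotent
\[\eps=1-\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma\in\Z_p[\Gamma].\]
Every $\Z_p[\Gamma]$-module decomposes as $V=V^\Gamma\oplus\eps V$, and the functor $V\mapsto\eps V$ is exact. By Definition \ref{Dregular}(2), $\Gamma$ is the decomposition group of each prime $w$ of $L'$ above $S$, so it acts on the cohomology of $L'_w$. The $\Gamma$-invariants of $\Cl(L')\otimes\Z_p$ are $\Cl(F')\otimes\Z_p$. Thus Definition \ref{Dregular}(3) says that
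\begin{equation}\label{Eclass}
\eps(\Cl(L')\otimes\Z_p)=0.
\end{equation}

\begin{proposition}\label{Pinjective}
Let $W$ be a finite $G_{F',S}$-module whose composition factors are all isomorphic to the trivial module $\Z/p$.
\begin{enumerate}
\item For each $w\mid p$, we have $\eps H^0(L'_w,W)=0$.
\item The restriction map $\eps H^1(G,W)\to\prod_{w\mid p}H^1(L'_w,W)$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is clear for $W=\Z/p$, and follows in general by left exactness.

For (2), first let $W=\Z/p$. Suppose that $w$ lies above $S$ but not above $p$. The groups $H^1(L'_w,\Z/p)$ and $H^1(F'_w,\Z/p)$ both have order $p^2$, and the second is the group of $\Gamma$-invariants of the first. Hence $\eps H^1(L'_w,\Z/p)=0$. A class in the kernel in (2) is therefore unramified everywhere. It lies in $\eps\Hom(\Cl(L'),\Z/p)$, which is zero by \eqref{Eclass}.

In general, choose an exact sequence $0\to W_1\to W\to\Z/p\to0$. By the first case, a class in the kernel comes from a class $a\in\eps H^1(G,W_1)$. For $w\mid p$, the restriction of $a$ to $L'_w$ comes from $\eps H^0(L'_w,\Z/p)=0$. So $a=0$, by induction on the order of $W$.
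\end{proof}

\begin{proposition}\label{Preal}
For each $e\geq1$, complex conjugation acts trivially on the subgroup $\eps H^1(G,\mu_{p^e})$ of $L'^*/L'^{*p^e}$.
\end{proposition}

\begin{proof}
Kummer theory gives an exact sequence
\[0\to\OO_{L',S}^*\otimes\Z/p^e\to H^1(G,\mu_{p^e})\to\Cl_S(L')[p^e]\to0.\]
The last term is killed by $\eps$, by \eqref{Eclass}. The group $\Gamma$ acts trivially on $\OO_{L',S}^*/\OO_{L'}^*$, since it fixes the primes above $S$. So $\eps H^1(G,\mu_{p^e})$ consists of the classes $\eps u$ with $u\in\OO_{L'}^*$.

As $L'$ is a CM field, $u/c(u)$ is a root of unity. The only roots of unity of $p$-power order in $L'$ are those in $\mu_p\subset F'$, and they are killed by $\eps$. Since $c$ commutes with $\Gamma$, it fixes $\eps u$.
\end{proof}

\section{A congruence for divisors supported in discs}\label{Sdiscs}

\subsection{Dividing a divisor by a power of $p$}

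Let $k$ be a finite unramified extension of $\Q_p$, and let $\Delta$ be the open disc
\[\Delta=\{u\mid v(u)>1/(p-1)\}.\]
For an effective $k$-rational divisor $E=\sum_i[u_i]$ on $\Delta$, set
\[R_E(T)=\prod_i(1-u_iT).\]
This polynomial lies in $1+pT\OO_k[T]$, because $k$ is unramified. If $\Phi$ is a power series converging on $\Delta$ and $E=\sum n_i[u_i]$ is any divisor, write $\Phi\langle E\rangle=\sum n_i\Phi(u_i)$.

\begin{lemma}\label{Ldivide}
Let $E^+$ and $E^-$ be effective $k$-rational divisors on $\Delta$ of the same degree $d\leq p-3$. Let $n\geq0$, and suppose that $R_{E^+}\equiv R_{E^-}\bmod p^{n+1}$. Then there are $k$-rational divisors $E_r$ of degree zero on $\Delta$ such that
\[\lim_{r\to\infty}\Phi\langle E_r\rangle=p^{-n}\,\Phi\langle E^+-E^-\rangle\]
for every power series $\Phi$ over a finite extension of $k$ which converges on $\Delta$.
\end{lemma}

\begin{proof}
Since $d+1<p-1$, there is a rational number $\rho>1/(p-1)$ with $1-d\rho>1/(p-1)$. Put $v_\rho(\sum b_iT^i)=\inf_i(v(b_i)-i\rho)$. Then
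\[v_\rho(R_{E^-}-1)\geq1-d\rho,\qquad v_\rho(R_{E^+}-R_{E^-})\geq n+1-d\rho.\]
It follows that $v_\rho(\log(R_{E^+}/R_{E^-}))\geq n+1-d\rho$. So the series
\[H=\exp\left(p^{-n}\log(R_{E^+}/R_{E^-})\right)\in1+Tk[[T]]\]
satisfies $v_\rho(H-1)>0$. Its truncation in degrees at most $r$ factors as $\prod_{i=1}^r(1-u_iT)$, where $v(u_i)\geq\rho$ and some $u_i$ may be zero. Let $E_r=\sum_i[u_i]-r[0]$.

For a divisor $E$ and $m\geq1$, let $s_m(E)=u^m\langle E\rangle$. When $E$ is effective, $\log R_E=-\sum_m s_m(E)T^m/m$. Hence
\[s_m(E_r)=p^{-n}s_m(E^+-E^-)\quad\text{for }m\leq r.\]
Also $v(s_m(E_r))\geq m\rho$ for all $m$ and $r$. If $\Phi=\sum a_mu^m$ converges on $\Delta$, then $v(a_m)+m\rho\to\infty$. So we can pass to the limit term by term.
\end{proof}

Let $C/k$ be a smooth projective curve with Jacobian $J$. By a \emph{disc in $C$} we mean a map $\phi:\Delta\to C$ over $k$ which is an analytic open immersion into a smooth projective curve, followed by a finite morphism to $C$. Let $\Log$ be the logarithm of the $p$-adic Lie group $J(k)$, and of $J$ over finite extensions of $k$. On a disc, abelian integrals are computed by integrating power series formally, whatever the reduction of the curve \cite[Section 3]{KRZB}. Thus the coordinates of $u\mapsto\Log[\phi(u)-\phi(0)]$ are power series converging on $\Delta$.

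\begin{definition}\label{Ddepth}
A divisor $D$ on $C/k$ has \emph{depth at least $n$} if it is a finite sum
\[D=\sum_\phi\phi_*(E_\phi^+-E_\phi^-),\]
where each $\phi$ is a disc in $C$ and each pair $E_\phi^\pm$ satisfies the hypotheses of Lemma \ref{Ldivide}. We regard the discs as part of the data. A function $f$ on $C$, defined over a finite extension of $k$, is \emph{admissible} if it has no zeros or poles on these discs.
\end{definition}

\begin{lemma}\label{Llocal}
Suppose that $D$ has depth at least $n$, and let $e\geq1$. There are $k$-rational divisors $D_r$ of degree zero, supported on the given discs, such that:
\begin{enumerate}
\item $[D]-p^n[D_r]\in J(k)_{\rm tors}+p^{n+e}J(k)$ for all large $r$;
\item $\log f(D_r)\to p^{-n}\log f(D)$ for every admissible $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{Ldivide} on each disc, push forward, and add. Then $\Log([D]-p^n[D_r])\to0$. The kernel of $\Log$ is $J(k)_{\rm tors}$, and $\Log(p^{n+e}J(k))$ is a neighborhood of zero. This gives (1).

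If $f$ is admissible, then $f\circ\phi$ is a constant times $1+h$, where $h$ takes values of positive valuation on $\Delta$. So $\log(f\circ\phi)$ is a power series converging on $\Delta$, and (2) follows.
\end{proof}

\subsection{The global congruence}

\begin{theorem}\label{Tcongruence}
Let $L/F$ be $S$-regular with group $\Gamma$. Let $C/F$ be a split cover of degree $p^e$ whose Jacobian has good reduction outside $S$. Let $f\in F'(C)^*$ have divisor divisible by $p^e$. Let $D$ be an $L$-rational divisor on $C$ which satisfies $\sum_{\gamma\in\Gamma}\gamma D=0$ and has depth at least $n$ at every prime of $L$ above $p$.

Let $\iota:L'\to\Qpbar$ be an embedding, and suppose that $f$ is admissible at the primes induced by $\iota$ and $\iota c$. Then
\[v\big(\log\iota(f(D))-\log\iota c(f(D))\big)>n+e.\]
\end{theorem}

\begin{proof}
For $w\mid p$, let $J_w$ be the pro-$p$ completion of $J(L'_w)$. By Lemma \ref{Lunipotent} and Proposition \ref{Pinjective}(1), the module $\eps J_w$ is torsion free. The trace condition on $D$ gives $\eps[D]=[D]$ in $J(L')\otimes\Z_p$.

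For each $w\mid p$, let $D_w$ be one of the divisors $D_r$ of Lemma \ref{Llocal} over $L_w$, with $r$ large. Applying $\eps$ to Lemma \ref{Llocal}(1) gives
\begin{equation}\label{Elocaldiv}
[D]=p^n\,\eps([D_w]+p^eY_w)\quad\text{in }J_w,
\end{equation}
for some $Y_w\in J_w$. So the Kummer class of $[D]$ in $\eps H^1(G,J[p^n])$ is trivial at every $w\mid p$. It is zero by Proposition \ref{Pinjective}(2). Therefore $[D]=p^nA$ for some $A\in\eps(J(L')\otimes\Z_p)$. Since $\eps J_w$ is torsion free, \eqref{Elocaldiv} implies that
\begin{equation}\label{Equotient}
A=\eps([D_w]+p^eY_w)\quad\text{in }J_w.
\end{equation}

Let $a\in L'^*$ represent the image of $A$ under \eqref{Edescent}. That map is $\Gamma$-equivariant, so the class of $a$ lies in $\eps H^1(G,\mu_{p^e})$. By Proposition \ref{Preal},
\begin{equation}\label{Ereal}
a/c(a)\in L'^{*p^e}.
\end{equation}

The field $L'_w$ has ramification index $p-1$, so the logarithm maps $L_w'^*$ into its maximal ideal $\m_w$. It induces a $\Gamma$-equivariant homomorphism
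\[L_w'^*/L_w'^{*p^e}\to\m_w/p^e\m_w.\]
Suppose that $f$ is admissible at $w$, and put $\lambda_w=p^{-n}\log f(D)\in L'_w$. By Lemma \ref{Llocal}(2), we may assume that $\log f(D_w)\equiv\lambda_w\bmod p^e\m_w$. The trace condition on $D$ shows that $f(D)$ has norm $1$ to $F'$, so $\eps\lambda_w=\lambda_w$. Now \eqref{Equotient} gives
\[\log a\equiv\eps\log f(D_w)\equiv\lambda_w\bmod p^e\m_w.\]
Apply this at the primes induced by $\iota$ and $\iota c$, and subtract. By \eqref{Ereal}, we have $\log\iota(a)-\log\iota c(a)\in p^e\m$. The result follows on multiplying by $p^n$.
\end{proof}

\section{Application to Fermat curves}\label{Sfermat}

Let $q$ be an odd prime. Until Theorem \ref{Tfermat}, let $N=pq$ and $e=v(N)$. Thus $e=1$ if $q\neq p$, and $e=2$ if $q=p$. As $N$ is odd, we can write the Fermat curve in the symmetric form
\[X:\quad x_1^N+x_2^N+x_3^N=0.\]

\subsection{Points over unramified fields}

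Let $k$ be a finite unramified extension of $\Q_p$. We write points of $X(k)$ with integral coordinates which are not all in $\m$. At least two of the coordinates are then units.

\begin{lemma}\label{Lresidue}
There is a finite set $\Sigma\subset\PP^2(\Fpbar)$, independent of $k$, which contains the reduction of every point of $X(k)$.
\end{lemma}

\begin{proof}
Let $a_i=x_i^q$, so that $a_1^p+a_2^p+a_3^p=0$. Then $a_3\equiv-(a_1+a_2)\bmod p$, and hence $a_3^p\equiv-(a_1+a_2)^p\bmod p^2$. Thus $(a_1:a_2)$ reduces to a zero of the binary form $((U+V)^p-U^p-V^p)/p$. This form is nonzero modulo $p$, since the coefficient of $U^{p-1}V$ is $1$. This leaves finitely many possibilities for the reduction of $(a_1:a_2:a_3)$, and so for that of $(x_1:x_2:x_3)$.
\end{proof}

\begin{lemma}\label{Ldisc}
Let $P=(x_1:x_2:x_3)\in X(k)$, where $x_2$ is a unit and $x_3=1$.
\begin{enumerate}
\item There is a disc $\phi(u)=(x_1+u:y(u):1)$ in $X$ with $\phi(0)=P$, such that $y(u)-x_2\in\m$ for all $u\in\Delta$.
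\item If $Q\in X(k)$ and $Q\equiv P\bmod p^{n+1}$, then $Q=\phi(u)$ for some $u\in p^{n+1}\OO_k$. In particular, $[Q]-[P]$ has depth at least $n$.
\item The coordinates of $Q=\phi(u)$ have the form $x_i+p^{n+1}\delta_i$, where $\delta_i\in\OO_k$ and
\begin{equation}\label{Etangent}
\sum_{i=1}^3x_i^{N-1}\delta_i\equiv0\bmod\m.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\geq1$, we have $v(\binom Nm)\geq e-v(m)$ and $v(m)\leq(m-1)/(p-1)$. Hence $v((x_1+u)^N-x_1^N)\geq e+v(u)$ for $u\in\Delta$. So the binomial series
\[y(u)=x_2\left(1-\frac{(x_1+u)^N-x_1^N}{x_2^N}\right)^{1/N}\]
converges on $\Delta$, and $v(y(u)-x_2)\geq v(u)$. This proves (1).

For (2), write $Q=(x_1+u:y:1)$. Then $y/y(u)$ is a root of unity in $1+p\OO_k$, so it equals $1$.

For (3), write $y(u)=x_2+\sum_{m\geq1}b_mu^m$. The estimate above gives $v(b_m)\geq-(m-1)/(p-1)$. So if $v(u)\geq n+1$, the terms with $m\geq2$ have valuation greater than $n+1$. Since $b_1=-(x_1/x_2)^{N-1}$, this proves \eqref{Etangent}.
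\end{proof}

We will apply Lemma \ref{Ldisc} after permuting the coordinates as needed.

\subsection{Conjugate points}

\begin{theorem}\label{Trigid}
Let $L/F$ be $S$-regular with group $\Gamma$, where $q\in S$ and $\mu_q\subset F'$. Let $P\in X(L)$ and $\gamma\in\Gamma$. If $\gamma P$ and $P$ have the same reduction at every prime of $L$ above $p$, then $\gamma P=P$.
\end{theorem}

\begin{proof}
Suppose that $\gamma P\neq P$. Let $n\geq0$ be the largest integer such that $\gamma P\equiv P\bmod p^{n+1}$ at every prime above $p$. Choose $\iota:L'\to\Qpbar$ so that $\iota\gamma P\not\equiv\iota P\bmod p^{n+2}$. As in Lemma \ref{Ldisc}, write
\begin{align*}
\iota P&=(x_i), & \iota\gamma P&=(x_i+p^{n+1}\delta_i),\\
\iota cP&=(x_i'), & \iota c\gamma P&=(x_i'+p^{n+1}\delta_i').
\end{align*}
Both $(x,\delta)$ and $(x',\delta')$ satisfy \eqref{Etangent}, and $\delta$ is not a multiple of $x$ modulo $\m$.

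Let $\{i,j,l\}=\{1,2,3\}$. We first note that
\begin{equation}\label{Ewronskian}
\text{if $x_l$ is a unit, then $x_i\delta_j-x_j\delta_i$ is a unit.}
\end{equation}
Indeed, otherwise we could subtract a multiple of $x$ from $\delta$ to make $\delta_i\equiv\delta_j\equiv0\bmod\m$. This preserves \eqref{Etangent}, which would then force $\delta_l\equiv0$.

The curve $C:y^{p^e}=-(1+t^N)$ is a split cover over $F$, with good reduction outside $pq$. There is a finite morphism
\[\pi_{ij}:X\to C,\qquad t=x_i/x_j,\quad y=(x_l/x_j)^{N/p^e}.\]
The divisor $D=\pi_{ij*}([\gamma P]-[P])$ has trace zero. By Lemma \ref{Ldisc}, it has depth at least $n$ at every prime above $p$. For $\xi,\xi'\in\mu_q$, the function $f=(t+\xi)/(t+\xi')$ has divisor divisible by $p^e$, and it pulls back to $(x_i+\xi x_j)/(x_i+\xi'x_j)$.

Put $I=\m$ if $q\neq p$, and $I=p\OO$ if $q=p$. Whenever $f$ is admissible at $\iota$ and at $\iota c$, Theorem \ref{Tcongruence} gives
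\begin{equation}\label{Ekey}
p^{-n-1}\log\iota(f(D))\equiv p^{-n-1}\log\iota c(f(D))\bmod I.
\end{equation}
We identify $\mu_q$ with its image under $\iota$, so that $\iota c(\xi)=\xi^{-1}$. Define
\[h(T)=\frac{\delta_i+T\delta_j}{x_i+Tx_j},\qquad h'(T)=\frac{T\delta_i'+\delta_j'}{Tx_i'+x_j'}.\]

Suppose that $x_l$ is a unit. Since $\prod_{\xi\in\mu_N}(x_i+\xi x_j)=-x_l^N$, every $x_i+\xi x_j$ is a unit. So $f$ is admissible at $\iota$, and the left side of \eqref{Ekey} is congruent to $h(\xi)-h(\xi')$ modulo $p$. Likewise, if $x_l'$ is a unit, then $f$ is admissible at $\iota c$, and the right side is congruent to $h'(\xi)-h'(\xi')$ modulo $p$.

\emph{Claim.} If $x_l$ and $x_l'$ are units, then the reduction of $h-h'$ in $\Fpbar(T)$ is constant, and $x_ix_i'\equiv x_jx_j'\bmod\m$.

To see this, let $b=h(1)-h'(1)$. The polynomial
\[Q(T)=(x_i+Tx_j)(Tx_i'+x_j')\big(h(T)-h'(T)-b\big)\]
has degree at most $2$. By \eqref{Ekey}, $Q(\xi)\in I$ for all $\xi\in\mu_q$. Interpolate $Q$ at three elements of $\mu_q$. The denominators in Lagrange's formula are units if $q\neq p$, and have valuation $2/(p-1)<1$ if $q=p$. In both cases $Q\equiv0\bmod\m$, which is the first assertion. By \eqref{Ewronskian}, the reduction of $h$ is nonconstant, with a pole at $-x_i/x_j\in\PP^1(\Fpbar)$. The reduction of $h'$ must have the same pole, and its only possible pole is $-x_j'/x_i'$. This proves the claim.

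Each of $x$ and $x'$ has at most one coordinate in $\m$. Up to a permutation of the indices, there are three cases.

\emph{Case 1: all $x_i$ and $x_i'$ are units.} We work modulo $\m$. Put $a_i=\delta_i/x_i$, $a_i'=\delta_i'/x_i'$ and $t_i=x_i^N$. By the claim, $x_ix_i'$ is independent of $i$. Comparing the values of $h-h'$ at $0$ and $\infty$ shows that $a_i+a_i'$ is also independent of $i$. The equation of $X$ and \eqref{Etangent}, applied at both points, now give
\[\sum t_i=\sum t_i^{-1}=0,\qquad\sum t_ia_i=\sum t_i^{-1}a_i=0.\]
The vectors $(t_i)$ and $(t_i^{-1})$ are linearly independent. Otherwise the three $t_i$ would agree up to sign, and their sum could not vanish because $p\geq5$. Hence $(a_i)$ is a multiple of $(1,1,1)$. So $\delta$ is a multiple of $x$, which is a contradiction.

\emph{Case 2: $x_1x_1'\in\m$, and the other four coordinates are units.} The claim with $l=3$ gives $x_1x_1'\equiv x_2x_2'\bmod\m$, which is false.

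\emph{Case 3: $x_1\in\m$ and $x_2'\in\m$.} Take $(i,j,l)=(3,1,2)$. We show that the right side of \eqref{Ekey} vanishes modulo $p$ for a suitable $f$.

For the disc at $\iota cP$, use the parameter $s=x_2/x_3$, which ranges over $\Delta$. On this disc,
\[x_1/x_3=-\eta\,(1+z(s)),\qquad z(s)=\sum_{m\geq1}\binom{1/N}{m}s^{Nm},\]
for a constant $\eta\in\mu_N$. The coefficient of $s^{Nm}$ has valuation at least $-m(e+1/(p-1))$. Moreover,
\[\frac{N}{p-1}-e-\frac1{p-1}>q-e\geq2.\]
It follows that $v(z(s))>1$ on $\Delta$. Since $N\geq15$, it also follows that $v(z(s_1)-z(s_2))\geq n+3$ whenever $s_1,s_2\in p\OO$ and $v(s_1-s_2)\geq n+1$.

As $q\geq3$, we can choose distinct $\xi,\xi'\in\mu_q$ which are both different from $\eta$. Then $v(1-\xi^{-1}\eta)\leq1/(p-1)$. So the function
\[1+\xi^{-1}x_1/x_3=(1-\xi^{-1}\eta)-\xi^{-1}\eta\,z(s)\]
does not vanish on the disc, and the ratio of its values at $\iota c\gamma P$ and $\iota cP$ lies in $1+p^{n+2}\OO$. The same is true for $\xi'$. Thus $f$ is admissible at $\iota c$, and the right side of \eqref{Ekey} lies in $p\OO$.

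At $\iota P$, the coordinate $x_2$ is a unit, so $f$ is admissible there too. Hence $h(\xi)-h(\xi')\in I$. But
\[h(\xi)-h(\xi')=\frac{(\xi-\xi')(x_3\delta_1-x_1\delta_3)}{(x_3+\xi x_1)(x_3+\xi'x_1)}.\]
By \eqref{Ewronskian}, this has valuation $0$ if $q\neq p$, and $1/(p-1)$ if $q=p$. This is a contradiction.
\end{proof}

\begin{remark}\label{Rprime}
For $N=p$, the only roots of unity available are those in $\mu_p$, and $e=1$. Theorem \ref{Tcongruence} then gives \eqref{Ekey} only modulo $\m$, while $h(\xi)-h(\xi')$ already lies in $\m$. So the congruence carries no information. A second factor in $N$ either separates the roots of unity modulo $\m$ or raises the precision of the congruence.
\end{remark}

\subsection{Finiteness in the tower}

\begin{theorem}\label{Tfermat}
Let $K$ be an abelian extension of $\Q$ in which finitely many primes ramify and in which $p\geq5$ is unramified. If $N$ is divisible by $pq$ for an odd prime $q$, then $X_N(K)$ is finite.
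\end{theorem}

\begin{proof}
There is a finite morphism $X_N\to X_{pq}$ over $\Q$, so we may assume that $N=pq$. Choose $a$ so that the set $\Sigma$ of Lemma \ref{Lresidue} lies in $\PP^2(\F_{p^a})$. By the Kronecker--Weber theorem, we may assume that $K=\Q(\mu_{M^\infty})$ with $p\nmid M$. Enlarge $M$ so that it is divisible by $p^a-1$, and by $q$ if $q\neq p$. Let $S$ be the set of primes dividing $pM$, and let $F=\Q(\mu_{M^m})$ with $m\geq1$ as in Corollary \ref{Cregular}.

Let $P\in X(K)$. Then $P\in X(L)$ for some $S$-regular extension $L/F$. Every $\gamma\in\Gal(L/F)$ fixes each prime of $L$ above $p$, and acts trivially on the subfield $\F_{p^a}$ of its residue field. By Lemma \ref{Lresidue}, $\gamma P$ and $P$ have the same reduction at these primes. So $\gamma P=P$ by Theorem \ref{Trigid}. Thus $X(K)=X(F)$, which is finite by \cite{Faltings}.
\end{proof}

The next deduction follows the argument of Granville \cite{Granville} and Heath-Brown \cite{HB} over $\Q$, with a lower bound for heights in abelian extensions as the additional input.

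\begin{corollary}\label{Cdensity}
Let $K$ be an abelian extension of $\Q$ in which finitely many primes ramify. The set of $N$ for which $X_N(K)$ has a nontrivial point has natural density zero.
\end{corollary}

\begin{proof}
Let $p,q\geq5$ be distinct primes which are unramified in $K$. If $(x:y:1)\in X_{pqr}(K)$, then $(x^r:y^r:1)$ belongs to the finite set $X_{pq}(K)$. So the logarithmic Weil heights of $x$ and $y$ are $O(1/r)$. By \cite{AD}, an element of $K^*$ which is not a root of unity has height at least $(\log5)/12$. Hence all points of $X_{pqr}(K)$ are trivial when $r$ is large.

Let $\mathcal P$ be a finite set of primes $p\geq5$ which are unramified in $K$. We have shown that all but finitely many of the exponents in question have at most one prime factor in $\mathcal P$. So their upper density is at most
\[\prod_{p\in\mathcal P}\Big(1-\frac1p\Big)\cdot\Big(1+\sum_{p\in\mathcal P}\frac1{p-1}\Big).\]
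This tends to zero as $\mathcal P$ exhausts the available primes.
\end{proof}

\section{Points of bounded degree on cyclic covers}\label{Sdegree}

In this section, $d\geq1$ and $p>2d+1$. Let $B\subset\Z[i]$ be a finite set which is stable under complex conjugation. We assume that, modulo each prime of $\Z[i]$ above $p$:
\begin{enumerate}
\item[(B1)] the elements of $B$ are distinct;
\item[(B2)] no nonzero polynomial over $\Fpbar$ of degree at most $d$ in each of two variables vanishes at all of the points $(b,\bar b)$, $b\in B$.
\end{enumerate}

\begin{example}\label{Egrid}
Let $p\equiv3\bmod4$ and $B=\{a+a'i\mid a,a'\in\Z,\ |a|,|a'|\leq d\}$. Condition (B1) is clear. A polynomial as in (B2) becomes a polynomial of total degree at most $2d$ in $(a,a')$. It cannot vanish on a grid with $2d+1$ distinct values in each direction, so (B2) holds. Both conditions depend only on $B$ modulo $p$, so $B$ can also be varied freely within this congruence class, subject to stability under conjugation.
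\end{example}

With $\zeta$ running over the primitive $p$th roots of unity, put
\[A_1(x)=\prod_\zeta\big(x-(1-\zeta)\big),\qquad A_2(x)=\prod_\zeta\big(x-(1-\zeta)^2\big).\]
These polynomials lie in $\Z[x]$ and are congruent to $x^{p-1}$ modulo $p$. Their constant terms are $p$ and $p^2$. Let $C/\Q$ be the smooth projective curve
\[y^p=g(x),\qquad g(x)=\prod_{b\in B}\frac{A_1(x-b)}{A_2(x-b)}.\]
It is a split cover of degree $p$ over $\Q(i)$.

Write $g=1+pr$. The reduction of $r$ modulo $p$ is defined and has a pole at each $b\in B$, so it is not zero. Let $\Sigma\subset\PP^1(\Fpbar)$ be its finite set of zeros. This set contains $\infty$ and is disjoint from the reduction of $B$.

\begin{lemma}\label{Lcover}
Let $k_0$ be a finite unramified extension of $\Q_p$ which contains $i$, and over whose residue field the points of $\Sigma$ are rational. Lift each finite point of $\Sigma$ to $x_0\in\OO_{k_0}$ and put $u=x-x_0$. At $\infty$, put $u=1/x$. Each of these parameters defines a disc in $C$ over $k_0$, with $y=(1+pr)^{1/p}$. If $k/k_0$ is finite and unramified, then every point of $C$ of degree at most $d$ over $k$ lies on one of these discs.
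\end{lemma}

\begin{proof}
In each case, $r$ is a power series in $u$ over $\OO_{k_0}$ whose constant term is divisible by $p$. So $v(r)>1/(p-1)$ on $\Delta$, and the binomial series for $(1+pr)^{1/p}$ converges there.

Let $(x,y)\in C(k_1)$, where $[k_1:k]\leq d$. Every positive valuation in $k_1$ is at least $1/d>2/(p-1)$. If $x-b\in\m$ for some $b\in B$, it follows that $v(g(x))=1-2=-1$. This is impossible, because the ramification index of $k_1$ is prime to $p$. So $x$ does not reduce to a point of $B$, and $r(x)$ is integral.

Now $y\equiv1\bmod\m$, so $v(y-1)>1/(p-1)$ and $v(y^p-1)>1$. Thus $x$ reduces to a point of $\Sigma$, and the corresponding $u$ lies in $\Delta$. Finally, $y$ equals the value of the binomial series, since $k_1$ contains no primitive $p$th root of unity.
\end{proof}

\begin{theorem}\label{Tdegree}
If $p\nmid M$, then $C$ has finitely many points of degree at most $d$ over $K=\Q(\mu_{M^\infty})$.
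\end{theorem}

\begin{proof}
Enlarge $M$ so that it is divisible by $4(p^a-1)$, where $\Sigma\subset\PP^1(\F_{p^a})$. Let $S$ contain the primes dividing $pM$ and the primes of bad reduction of $C$. Let $F=\Q(\mu_{M^m})$ with $m\geq1$ as in Corollary \ref{Cregular}. We first show that every effective $K$-rational divisor $Z$ of degree at most $d$ is defined over $F$.

The divisor $Z$ is defined over an $S$-regular extension $L/F$. Suppose that $D=\gamma Z-Z$ is nonzero for some $\gamma\in\Gal(L/F)$. At a prime $w\mid p$, Lemma \ref{Lcover} gives $Z=\sum_\phi\phi_*Z_\phi$, where the discs $\phi$ are defined over $F_w$. Hence $\gamma Z=\sum_\phi\phi_*\gamma Z_\phi$. Let $n\geq0$ be the largest integer such that
\[R_{\gamma Z_\phi}\equiv R_{Z_\phi}\bmod p^{n+1}\]
for all $w$ and $\phi$. Since $d\leq p-3$, the divisor $D$ has depth at least $n$ at every $w\mid p$.

For an embedding $\iota:L'\to\Qpbar$, let $H_\phi\in T\Fpbar[T]$ be the reduction of $p^{-n-1}\iota(R_{\gamma Z_\phi}-R_{Z_\phi})$. Writing $x_\phi\in\Sigma$ for the center of $\phi$, define
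\[\Psi_\iota(t)=H_\infty(t)+\sum_{x_\phi\neq\infty}H_\phi\Big(\frac1{t-x_\phi}\Big).\]
This is a rational function of degree at most $d$ with no poles on $B$. By the maximality of $n$, we can choose $\iota$ so that $\Psi_\iota$ is nonconstant.

Fix $\zeta$. For $b_1,b_2\in B$, let $\alpha_j=b_j+1-\zeta$ and $f=(x-\alpha_1)/(x-\alpha_2)$. The divisor of $f$ is divisible by $p$, and $f$ is admissible at every prime above $p$. On a disc with finite center $x_0$, we have
\[x-\alpha=(x_0-\alpha)\Big(1-\frac{u}{\alpha-x_0}\Big).\]
On the disc at $\infty$, we have $f=(1-\alpha_1u)/(1-\alpha_2u)$. Therefore
\[p^{-n-1}\log\iota(f(D))\equiv\Psi_\iota(\iota b_1)-\Psi_\iota(\iota b_2)\bmod\m,\]
and the same holds with $\iota c$ in place of $\iota$. By Theorem \ref{Tcongruence}, the value
\[\Psi_\iota(\iota b)-\Psi_{\iota c}(\iota\bar b)\in\Fpbar\]
is independent of $b\in B$. Clearing denominators gives a polynomial which contradicts (B2); it is nonzero because $\Psi_\iota$ is nonconstant. So $Z$ is defined over $F$.

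It follows that every point of degree at most $d$ over $K$ has degree at most $d$ over the number field $F$. By a theorem of Frey \cite{Frey}, based on work of Faltings, a curve with infinitely many such points has a map to $\PP^1$ of degree at most $2d$. As $2d<p$, the Castelnuovo--Severi inequality for that map and $x$ would bound the genus of $C$ by $(p-1)(2d-1)$. But $x$ has $2(p-1)|B|$ branch points, so the genus is $(p-1)((p-1)|B|-1)$, which is larger. This completes the proof.
\end{proof}

\end{document}
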